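\documentclass[a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\rk}{rank}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\title{Orienting graphs acyclically with prescribed in-degree parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies acyclic orientations in which the parity of every in-degree is prescribed. A randomized polynomial-time algorithm for finding them has been known for twenty years, but it has remained open whether the existence problem is in P, or even in co-NP. We characterize the graphs that have such an orientation by means of a min--max formula. The obstructions are ways of writing an associated Eulerian graph as a sum, modulo two, of complete graphs and graphs constrained only by parity. In addition, we describe a deterministic polynomial-time algorithm that finds an acyclic orientation meeting as many of the prescriptions as possible, together with a certificate of optimality. In particular, dual-critical graphs can be recognized in polynomial time.
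\end{abstract}

\section{Introduction}

An acyclic orientation of a graph is determined by its in-degrees. Huber et al.~\cite[Theorem~2]{huber} use this fact to orient undirected phylogenetic networks: given the root and the desired in-degrees, they process one vertex at a time, and every step is forced. When the in-degrees are not given, they search over the possible in-degree vectors.

A natural intermediate situation is that only the parities of the in-degrees are given. For a graph $G=(V,E)$ and $T\subseteq V$, an orientation is \emph{$T$-odd} if the vertices of odd in-degree are precisely those in $T$. Such an orientation is easy to find when directed cycles are allowed~\cite{chevalier}. The acyclic version was raised by Frank and Kir\'aly~\cite{frank}, and finding a good characterization for it is listed among the Egres open problems~\cite{egres}.

\medskip
\noindent\fbox{\parbox{0.85\linewidth}{
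{\sc Acyclic Parity Orientation}\\
{\bf Input:} A graph $G=(V,E)$ and a set $T\subseteq V$.\\
{\bf Output:} An acyclic $T$-odd orientation of $G$ if there is one, and NO otherwise.}}
\medskip

In this paper, we settle both the characterization and the complexity of this problem. Our first result is a min--max formula for the largest number of vertices of odd in-degree in an acyclic orientation of an Eulerian graph (Theorem~\ref{thm:minmax}). Our second is a deterministic polynomial-time algorithm that computes both sides of the formula (Theorem~\ref{thm:alg}). Adding two vertices to $G$ then solves {\sc Acyclic Parity Orientation}, as well as its optimization version (Corollary~\ref{cor:main}).

The starting point is the uniqueness used in~\cite{huber}. All in-degree vectors can be handled at once, as the monomials of the graph polynomial. Because an acyclic orientation is the only orientation with its in-degrees, its monomial survives reduction modulo two, where derivatives detect parities. In the first part of the paper, we deduce that more than half of the edges at any vertex of an Eulerian graph are safe to contract. Two majorities intersect, so we can contract in two related graphs simultaneously, and this gives two lemmas on the effect of adding a triangle. In the second part, we use these lemmas to lift a decomposition of a contracted graph to the original graph.

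The closest earlier work is that of B.~Szegedy and C.~Szegedy~\cite{szegedy,thesis}. They express the problem as the rank of a symbolic matrix in characteristic two, which gives a randomized algorithm. Our Lemma~\ref{lem:convert} is essentially the cographic case of their theorem, in Laplacian form. Kir\'aly and Kisfaludi-Bak~\cite{kiraly} give deterministic algorithms when $|T|=|V|-1$ and $G$ is planar or cubic, the cubic case being governed by Nebesk\'y's formula for the maximum genus~\cite{nebesky}. Gravier, Petiteau and Sivignon show that the problem is NP-complete for partly-directed graphs~\cite{gps25}. In 2026 they solved it for grids, cylinders and large tori, and recorded membership in co-NP as open~\cite{gps26}. The link between orientations and the graph polynomial is from Alon and Tarsi~\cite{alon}. Lastly, improving either a rank or an auxiliary dimension at each step is an idea from the matching algorithms of Lov\'asz~\cite{lovasz} and Geelen~\cite{geelen}.

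\section{Preliminaries}

Graphs are finite and simple. This loses nothing, as parallel edges point the same way in an acyclic orientation and can be deleted in pairs. A graph is \emph{Eulerian} if all its degrees are even; it need not be connected. The \emph{support} of a graph is its set of non-isolated vertices, and we add or drop isolated vertices freely. The \emph{sum} $G+G'$ is the graph whose edge set is the symmetric difference of $E(G)$ and $E(G')$.

For distinct vertices $u$ and $v$, the graph $G/uv$ is obtained by merging $u$ into $v$, deleting the edge $uv$ if present, and deleting both edges of each resulting parallel pair. The merged vertex is called $v$. We call this an \emph{identification}, and a \emph{contraction} if $uv$ is an edge. Identification commutes with sums and preserves being Eulerian.

An \emph{ordering} of $G$ is a linear order of its vertices. Directing each edge towards its later end gives an acyclic orientation, and all acyclic orientations arise in this way. A vertex is \emph{odd} or \emph{even} according to its in-degree, and the \emph{value} of the ordering is the number of odd vertices. Let $\rho(G)$ be the maximum value of an ordering. A \emph{$k$-witness} for $G$ is an ordering of value at least $k$. Throughout, ``we can find'' means in deterministic polynomial time.

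\begin{lemma}\label{lem:basic}
Let $G$ and $G'$ be graphs.
\begin{enumerate}
\item The value of every ordering of $G$ is congruent to $|E(G)|$ modulo two.
\item The value of an ordering on $G+G'$ is at most the sum of its values on $G$ and $G'$. In particular, if $t$ is a triangle, a $k$-witness for $G$ is a $(k-1)$-witness for $G+t$.
\item From a $k$-witness for $G/uv$ we can find a $k$-witness for $G$, and a $(k+1)$-witness if $uv$ is an edge.
\item If $G$ is Eulerian and its support lies in a set of $s\ge2$ vertices, then $\rho(G)\le s-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The in-degrees sum to $|E(G)|$, giving (i). For (ii), a vertex that is odd in $G+G'$ is odd in $G$ or in $G'$, and every ordering of a triangle has value one. For (iv), the first and last of the $s$ vertices are even.

To prove (iii), replace the merged vertex by $u$ and $v$ in consecutive positions. No other vertex changes parity. If $uv$ is not an edge and the merged vertex was odd, then one of $u,v$ is odd. Suppose $uv$ is an edge. If the merged vertex was even, then exactly one of $u,v$ is odd, whichever comes first. If it was odd, then $u$ and $v$ have the same parity. Swapping them changes both parities, so we can make both odd.
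\end{proof}

We refer to the operation in (iii) as \emph{undoing} an identification.

\begin{definition}
Let $B$ be a non-empty Eulerian graph whose support has $s$ vertices. The \emph{cost} of $B$ is
\[
c(B)=\begin{cases}
(s-1)/2, & \text{if $B$ is complete on its support;}\\
s-2, & \text{if it is not, and $|E(B)|\equiv s \pmod 2$;}\\
s-3, & \text{otherwise.}
\end{cases}
\]
A \emph{decomposition} of an Eulerian graph $H$ is a list of non-empty Eulerian graphs on $V(H)$ with sum $H$. Its cost is the sum of their costs.
\end{definition}

Every ordering of a complete Eulerian graph $B$ has value $c(B)$. Hence, by Lemma~\ref{lem:basic}, $\rho(H)$ is at most the cost of any decomposition of $H$. We will show that equality can always be attained.

\section{From in-degree vectors to matrices}

Fix a finite field $\F$ of characteristic two. If the input has $n$ vertices, every graph we construct has $O(n)$ vertices, and it suffices to take $|\F|$ to be a large constant times $n^4$. For a graph $G=(V,E)$ and $S\subseteq V$, define the following polynomials over $\F$:
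\[
Q_G=\prod_{ab\in E}(y_a+y_b),\qquad F^G_S=\Big(\prod_{a\in S}\frac{\partial}{\partial y_a}\Big)Q_G .
\]
A \emph{point} is an injective map $y\colon V\to\F$. At a point, or more generally wherever $Q_G(y)\ne0$, let
\[
L_G=L_G(y)=\sum_{ab\in E}\frac{(e_a+e_b)(e_a+e_b)^{\top}}{y_a+y_b},
\]
where the $e_a$ are the unit vectors. Then $L_{G+G'}=L_G+L_{G'}$. If $G$ is Eulerian, the kernel of $L_G$ contains the all-ones vector $\mathbf 1$ and the vector $y$.

We write $L[S]$ for a principal submatrix, and use three standard facts about symmetric matrices. The range is the orthogonal complement of the kernel. If $S$ indexes a basis of the rows, then $L[S]$ is nonsingular. If two ranges meet only in zero, the rank of the sum is the sum of the ranks.

\begin{lemma}\label{lem:poly}
Let $S\subseteq V$.
\begin{enumerate}
\item $F^G_S=Q_G\det L_G[S]$ wherever $Q_G\neq0$.
\item If $x\in S$ has degree $d$, then $F^G_S$ involves only even powers of $y_x$, all less than $d$.
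\item If $x\in S$ and $b$ is a neighbour of $x$, then substituting $y_b$ for $y_x$ in $F^G_S$ gives $q^2F^{G/xb}_{S-x}$, where $q$ is the product of $y_b+y_c$ over the common neighbours $c$ of $x$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the vertex-edge incidence matrix. By the product rule, $F^G_S/Q_G$ is the sum, over the sets $J$ of $|S|$ edges, of $\operatorname{per}M[S,J]/\prod_{ab\in J}(y_a+y_b)$. Modulo two, this permanent equals $(\det M[S,J])^2$, so (i) is the Cauchy--Binet formula. Part (ii) holds because $F^G_S$ is the $y_x$-derivative of a polynomial of degree at most $d$ in $y_x$.

For (iii), write $Q_G=(y_x+y_b)Q'$ and let $\sigma$ denote the substitution. If $b\notin S$, the product rule gives $\sigma F^G_S=\sigma\partial_{S-x}Q'=\partial_{S-x}\sigma Q'$. If $b\in S$, it gives $\sigma(\partial_x+\partial_b)\partial_{S-x-b}Q'$, which again equals $\partial_{S-x}\sigma Q'$ by the chain rule. Finally, $\sigma Q'=q^2Q_{G/xb}$, and squares have zero derivatives.
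\end{proof}

By (i), we can evaluate $F^G_S$ at any point, and hence anywhere by interpolation along a line. We will often \emph{combine} non-roots, as follows. Suppose we know a non-root for each of $O(n^2)$ polynomials of degree $O(n^2)$ that we can evaluate. Take a common non-root of the first few and a non-root of the next. None of these polynomials vanishes on the whole line through the two, so a search along the line finds a common non-root. Repeating this gives a common non-root of them all. By including the polynomials $y_a+y_b$, we can make it injective.

\begin{lemma}\label{lem:convert}
Let $G$ be a graph.
\begin{enumerate}
\item From a $k$-witness for $G$ we can find a point at which $\rk L_G\ge k$.
\item From a point at which $\rk L_G\ge k$ we can find a $k$-witness for $G$.
\item If $G$ is Eulerian, the witness in \textup{(ii)} can be made to start and end with any two prescribed distinct vertices.
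\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $S$ be the set of odd vertices of the witness. The coefficient of $\prod_a y_a^{d_a}$ in $Q_G$ counts the orientations with in-degrees $(d_a)$. For the in-degrees of the witness there is only one orientation since, as in~\cite{huber}, the edges at the first vertex are forced, then those at the second, and so on. This monomial therefore has coefficient one, and so $F^G_S\ne0$. To find a non-root, peel off the last vertex $x$. The leading coefficient of $F^G_S$ in $y_x$ is $F^{G-x}_{S-x}$, so a non-root of the latter extends to a non-root of the former. Make it injective and apply Lemma~\ref{lem:poly}(i).

For (ii), let $S$ index a basis of the rows at the point $y$, so that $F^G_S(y)\ne0$. Pick $x\in S$, of degree $d$ say. With the other coordinates fixed, $F^G_S$ is a non-zero polynomial in $y_x$ of degree less than $d$. Hence some neighbour $b$ gives a non-root $y_b$, and $F^{G/xb}_{S-x}(y)\ne0$ by Lemma~\ref{lem:poly}(iii). Contract all vertices of $S$ in this way, order the remaining vertices arbitrarily, and undo the $|S|$ contractions.

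For (iii), since $\mathbf 1$ and $y$ lie in the kernel, $S$ can avoid the two prescribed vertices. Put them first and last before undoing the contractions. The first and last vertices of an Eulerian graph are even, so the proof of Lemma~\ref{lem:basic}(iii) allows them to keep their places.
\end{proof}

From now on we pass freely between witnesses and points. In particular, given several witnesses, we can find one point at which all the corresponding rank bounds hold. The next two lemmas are the first consequences.

\begin{lemma}\label{lem:majority}
Let $G$ be Eulerian and let $x$ be a vertex of degree $d>0$. From a $k$-witness for $G$ we can find $(k-1)$-witnesses for $G/xb$ for all but at most $d/2-1$ of the neighbours $b$ of $x$.
\end{lemma}

\begin{proof}
Take a point with $\rk L_G\ge k$. Row $x$ is non-zero, so it belongs to a basis $S$ of the rows. By Lemma~\ref{lem:poly}(ii), with the other coordinates fixed, $F^G_S$ is a non-zero polynomial in $y_x^2$ of degree at most $d/2-1$. Squaring is injective on $\F$, so at most $d/2-1$ of the values $y_b$ are roots. Apply Lemma~\ref{lem:poly}(iii) to the others.
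\end{proof}

\begin{lemma}\label{lem:twosum}
Let $B$ and $B'$ be Eulerian graphs whose supports share at most two vertices. From a $k$-witness for $B$ and a $k'$-witness for $B'$ we can find a $(k+k')$-witness for $B+B'$.
\end{lemma}

\begin{proof}
At any point, a vector in the ranges of both $L_B$ and $L_{B'}$ has at most two non-zero entries and is orthogonal to $\mathbf 1$ and $y$. It is therefore zero, and so the ranks add.
\end{proof}

\section{Adding a triangle}

In this section, $u$ and $v$ are fixed distinct vertices, and $t_b$ denotes the triangle on $\{b,u,v\}$. We prove the two lemmas on which the lifting argument of Section~\ref{sec:decomp} depends.

\subsection{Comparing two identifications}

The first lemma implies that, if $\rho(X/uv)\le\rho(X/a'a/uv)$, then $\rho(X+t_a)\le\rho(X/a'a)+1$. Note that it is symmetric in $a$ and $a'$.

\begin{lemma}\label{lem:four}
Let $X$ be Eulerian and let $a,a',u,v$ be distinct vertices with $a$ and $a'$ non-adjacent. From a $(k+2)$-witness for $X+t_a$ and an $\ell$-witness for $X/a'a/uv$, we can find a $(k+1)$-witness for $X/a'a$ or an $(\ell+1)$-witness for $X/uv$.
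\end{lemma}

\begin{proof}
The proof is by induction on the number of vertices. Put $Y=X/a'a/uv$, and call the vertices other than $a,a',u,v$ \emph{outer}.

First suppose that an outer vertex $x$, of degree $d$, is adjacent to exactly one of $a$ and $a'$. Then $x$ is not isolated in $Y$. If $x$ is not adjacent to both $u$ and $v$, its $d$ neighbours in $X+t_a$ correspond bijectively to its neighbours in $Y$. Lemma~\ref{lem:majority}, applied to both graphs, excludes at most $d-2$ of them. If $x$ is adjacent to both $u$ and $v$, its other $d-2$ neighbours correspond to its neighbours in $Y$, and at most $(d/2-1)+(d/2-2)=d-3$ of these are excluded.

In either case there is a neighbour $b$ such that, with $X'=X/xb$, we have a $(k+1)$-witness for $X'+t_a$ and an $(\ell-1)$-witness for $X'/a'a/uv$. The vertices $a,a'$ are still non-adjacent. By induction we find a $k$-witness for $X'/a'a$ or an $\ell$-witness for $X'/uv$. The edge $xb$ survives in both $X/a'a$ and $X/uv$, so undoing its contraction gives what we need.

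Now suppose that $a$ and $a'$ have the same outer neighbours, and at least one. As their degrees are even, they have the same non-empty neighbourhood in $X/uv$, and $a$ is isolated in $Y$. In the witness for $Y$, remove $a$ and insert $a$ and $a'$ directly after their first neighbour. Both are odd and no other parity changes, so this is an $(\ell+2)$-witness for $X/uv$.

Lastly, suppose that $a$ and $a'$ have no outer neighbours. Then each is isolated or has neighbourhood $\{u,v\}$. If one of them is isolated, $X$ is a copy of $X/a'a$. Otherwise, $X+t_a=X/a'a+t_{a'}$. In both cases $X+t_a$ differs from a copy of $X/a'a$ by a triangle, and Lemma~\ref{lem:basic}(ii) gives a $(k+1)$-witness for $X/a'a$.
\end{proof}

\subsection{Triangles that lower the maximum}

Let $\Lambda$ be the set of all vertices $b$ with $\rho(X+t_b)<\rho(X)$. The second lemma implies that some graph $Z$ on $\Lambda\cup\{u,v\}$ has $\rho(Z)=|\Lambda|$ and $\rho(X+Z)=\rho(X)-|\Lambda|$. Since an algorithm knows neither $\rho(X)$ nor $\Lambda$, we state it for guesses of both.

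\begin{lemma}\label{lem:line}
Let $X$ be Eulerian, let $V(X)-\{u,v\}$ be partitioned into sets $\Lambda$ and $W$, and put $\lambda=|\Lambda|$. Suppose we have a $k$-witness for $X$ and, for each $x\in W$, a $(k+1)$-witness for $X+t_x$. Call a $(k+1)$-witness for $X$, or for $X+t_b$ with $b\in\Lambda$, an \emph{escape}.

Then we can find either an escape, or an Eulerian graph $Z$ on $\Lambda\cup\{u,v\}$ with $\rho(Z)=\lambda$ and the following property: from any $(k-\lambda+1)$-witness for $X+Z$ we can find an escape.
\end{lemma}

\begin{proof}
Write $L=L_X$ and $F_S=F^X_S$. At a point $y$, the matrix $L_{t_b}$ is a non-zero multiple of $\tau_b\tau_b^\top$, where
\[
\tau_b=(y_u+y_v)e_b+(y_b+y_v)e_u+(y_b+y_u)e_v .
\]
Thus adding $t_b$ raises the rank exactly when $\tau_b$ is outside the range. The vectors $\tau_b$ with $b\in\Lambda$ form a basis of the space $U$ of vectors that are supported on $\Lambda\cup\{u,v\}$ and orthogonal to $\mathbf 1$ and $y$. A point with $\rk L\ge k$ gives an escape unless $\rk L=k$ and the range of $L$ contains $U$. We may assume that the latter holds at every such point we meet.

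Call $S\subseteq V(X)-\{u,v\}$ a \emph{basis at $y$} if $|S|=k$ and $F_S(y)\neq0$. A non-zero vector in the range of $L$ is then non-zero on $S$, so $\Lambda\subseteq S$. Put $\Gamma=(L[S]^{-1})[\Lambda]$. If $b,b'\in\Lambda$ and $g$ is the solution of $Lg=\tau_{b'}$ supported on $S$, then $\tau_b^\top g=(y_u+y_v)^2\Gamma_{bb'}$. As $\tau_b$ is orthogonal to the kernel, $\tau_b^\top g$ is the same for all solutions $g$. Hence $\Gamma$ does not depend on the basis. By Jacobi's identity for complementary minors,
\begin{equation}\label{eq:jacobi}
\det\Gamma[D]=F_{S-D}/F_S\qquad\text{for all }D\subseteq\Lambda .
\end{equation}

Take a point $y^0$ at which the rank bounds of all the given witnesses hold, and a basis $S$ at $y^0$. For $x\in W$, the vector $\tau_x$ is outside the range, so no non-zero vector in the range is supported on $\{u,v,x\}$. Hence there is also a basis $S_x$ at $y^0$ with $x\notin S_x$.

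We use the following claim twice.
\begin{quote}
$(*)$ Let $Y$ be obtained from $X$ by $k-\lambda$ contractions, each merging a vertex of $W$ into a neighbour. From a $\lambda$-witness for $Y$ we can find an escape, unless the support of $Y$ lies in $\Lambda\cup\{u,v\}$.
\end{quote}
To see this, take a point with $\rk L_Y\ge\lambda$. If the range of $L_Y$ is $U$, all other vertices are isolated. If not, we get a $(\lambda+1)$-witness for $Y$, or for $Y+t_b$ with $b\in\Lambda$. Undoing the contractions gives an escape.

\emph{Constructing $Z$.} Contract the vertices of $S-\Lambda$ as in the proof of Lemma~\ref{lem:convert}(ii). This gives graphs $X=X_0,\dots,X_s$ and sets $S=S_0\supset\dots\supset S_s=\Lambda$ with $F^{X_i}_{S_i}(y^0)\ne0$. By $(*)$, we may assume that $Z=X_s$ is a graph on $\Lambda\cup\{u,v\}$. It has a $\lambda$-witness, so $\rho(Z)=\lambda$ by Lemma~\ref{lem:basic}(iv).

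Now suppose we are given a $(k-\lambda+1)$-witness for $X+Z$. We find an escape in three steps.

\emph{Step 1: $\Gamma$ depends on the coordinates in $W$.} Take a point at which $\rk(L+L_Z)>k-\lambda$, $F_S\ne0$ and $F^Z_\Lambda\ne0$. The range of $L_Z$ lies in $U$, so $L_Z$ vanishes on the kernel of $L$, and $L+L_Z$ has the same rank as $(L+L_Z)[S]$. If $\Gamma$ were the inverse of $L_Z[\Lambda]$, then $(L+L_Z)[S]$ would annihilate the $\lambda$ columns of $L[S]^{-1}$ indexed by $\Lambda$, contradicting the rank bound. So $\Gamma\ne L_Z[\Lambda]^{-1}$.

In characteristic two, a symmetric matrix is determined by its principal minors of orders one and two. Hence we find $D\subseteq\Lambda$ such that $F_{S-D}/F_S\ne F^Z_{\Lambda-D}/F^Z_\Lambda$ at this point. Let $y'$ agree with $y$ outside $W$ and consist of new variables on $W$, and put
\[
P_i(y,y')=F_{S-D}(y)\,F^{X_i}_{S_i}(y')+F_S(y)\,F^{X_i}_{S_i-D}(y').
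\]
We have a non-root of $P_s$. By Lemma~\ref{lem:poly}(iii), a non-root of $P_i$ with $y'$ injective gives a non-root of $P_{i-1}$. Restoring injectivity each time, we obtain a non-root of $P_0$.

\emph{Step 2: $\Gamma$ depends on a single coordinate.} Consider the hybrids obtained by changing $y$ into $y'$ one coordinate at a time. By combining non-roots, we can arrange that $P_0(y,y')\neq 0$ and that every hybrid is a point at which $S$ and all the $S_x$ are bases. By~\eqref{eq:jacobi}, $\det\Gamma[D]$ differs at $y$ and $y'$. It therefore differs at two consecutive hybrids $\eta$ and $\eta'$, which disagree at just one vertex $x\in W$. Computing $\Gamma$ from $S_x$ gives
\begin{equation}\label{eq:psi}
F_{S_x-D}(\eta)\,F_{S_x}(\eta')+F_{S_x}(\eta)\,F_{S_x-D}(\eta')\ne0 .
\end{equation}

\emph{Step 3: contracting the other vertices.} Let $c\in S_x-\Lambda$ have degree $d$, and note that $d>0$ by~\eqref{eq:psi}. View the left side of~\eqref{eq:psi} as a polynomial in the common value $z=\eta_c=\eta'_c$. By Lemma~\ref{lem:poly}(ii), it is a non-zero polynomial in $z^2$ of degree at most $d-2$. As $c$ has at least $d-1$ neighbours other than $x$, one of them, $b$ say, gives a non-root $\eta_b=\eta'_b$. By Lemma~\ref{lem:poly}(iii), \eqref{eq:psi} then holds for $X/cb$ and $S_x-c$.

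Repeating this, we reach a graph $Y$ for which~\eqref{eq:psi} holds with $\Lambda$ in place of $S_x$. Then $F^Y_\Lambda$ is non-zero at $\eta$ or $\eta'$, so we have a $\lambda$-witness for $Y$. Moreover, $x$ is not isolated in $Y$, since otherwise the two terms in~\eqref{eq:psi} would cancel. Thus $(*)$ gives an escape.
\end{proof}

\section{Finding an optimal decomposition}\label{sec:decomp}

We aim to show that a non-complete Eulerian graph $H$ with $n$ vertices, none isolated, and $\rho(H)\le n-4$ is the sum of two non-empty Eulerian graphs whose values of $\rho$ add up to $\rho(H)$. The algorithm knows only a lower bound $r$ on $\rho(H)$, so its candidates may turn out to be wrong. This leads to the following definition.

\begin{definition}
A \emph{proposal} for an Eulerian graph $H$ is a decomposition $(B,B')$ of $H$ into two graphs. An \emph{$r$-refutation} of it is a pair of orderings, of $B$ and of $B'$, whose values sum to more than $r$.
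\end{definition}

The procedures below make a proposal, wait for it to be refuted, and then continue.

\subsection{Lifting a proposal}

\begin{lemma}\label{lem:lift}
Let $H$ be an Eulerian graph on $n$ vertices, none isolated, given with an ordering of value $r\le n-4$. Let $uv$ be an edge, and suppose we have an $(r-1)$-witness and a proposal $(C,C')$ for $H/uv$. There is a polynomial-time procedure that makes proposals for $H$ and, if each is answered by an $r$-refutation, ends with an $(r+1)$-witness for $H$ or an $(r-1)$-refutation of $(C,C')$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_h$ be the vertices other than $u$ and $v$. Let $Y_i$ be the sum of $C$ and the graph obtained from $C'$ by renaming $a_1,\dots,a_i$ as new vertices $a'_1,\dots,a'_i$. Then $Y_0=H/uv$ and $Y_i/a_i'a_i=Y_{i-1}$, so we have an $(r-1)$-witness for every $Y_i$. An $r$-witness for any $Y_i$ gives an $(r-1)$-refutation of $(C,C')$, by Lemma~\ref{lem:basic}(ii). Let $\pi$ be the operation of merging every $a'_j$ back into $a_j$.

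\emph{Step 1: triangles.} For each $i$, propose $(t_{a_i},H+t_{a_i})$. The refutation gives an $r$-witness for $H+t_{a_i}$, which is an $(r+1)$-witness by parity.

\emph{Step 2: splitting the vertices.} Starting with $X_0=H$, we construct Eulerian graphs $X_i$ in which $a_i$ and $a_i'$ are non-adjacent and
\[
X_i/a'_ia_i=X_{i-1},\qquad X_i/uv=Y_i .
\]
Write $a=a_i$ and $a'=a'_i$. We have $Y_i=Y_{i-1}+J$, where $J$ is the complete bipartite graph between $\{a,a'\}$ and the neighbourhood of $a'$ in $Y_i$. Let $R$ be the $4$-cycle $a\,u\,a'\,v$. Both $X_{i-1}+J$ and $X_{i-1}+J+R$ have the required properties, and we choose between them as follows.

By undoing identifications, we have an $r$-witness for $X_{i-1}$ and an $(r+1)$-witness for $X_{i-1}+t_a$. Take a point $y$ for both. If $\rk L_{X_{i-1}}>r$, go to Step~4. Otherwise, $\tau_a$ is outside the range of $L_{X_{i-1}}$. Put $y_{a'}=y_a$. In the matrix of either candidate, add row and column $a'$ to row and column $a$. The result is $L_{X_{i-1}}$ bordered by the vector
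\[
\sum_{b\,:\,a'b\text{ is an edge}}\frac{e_a+e_b}{y_a+y_b}.
\]
The border vectors of the two candidates differ by a non-zero multiple of $\tau_a$, so at least one is outside the range of $L_{X_{i-1}}$. The corresponding matrix has rank more than $r$, so we obtain an $(r+1)$-witness for that candidate. Let $X_i$ be the \emph{other} candidate. Thus we have an $(r+1)$-witness for $X_i+R$.

\emph{Step 3: the lifted proposal.} Like $Y_h$, the graph $X_h$ has no edge between $\{a_1,\dots,a_h\}$ and $\{a'_1,\dots,a'_h\}$. Let $B$ consist of the edges of $X_h$ meeting the first set, together with $uv$ if this is needed to make $B$ Eulerian, and put $B'=X_h+B$. Then $B/uv=C$ and $B'/uv$ is a copy of $C'$, so both are non-empty. Propose $(B,\pi B')$. The supports of $B$ and $B'$ share at most $u$ and $v$, so Lemma~\ref{lem:twosum} turns the refutation into an $(r+1)$-witness for $X_h$.

\emph{Step 4: descending.} We now have an $(r+1)$-witness for some $X_i$. If $i=0$, we are done. Otherwise, we show how to find an $(r+1)$-witness for $X_{i-1}$, with which this step is repeated, or an $r$-witness for $Y_i$, with which the procedure ends. Write $X=X_i$, and let $a$, $a'$ and $R$ be as in Step~2. By Lemma~\ref{lem:four} with $k=r$ and $\ell=r-1$, it suffices to find an $(r+2)$-witness for $X+t_a$ or for $X+t_{a'}$.

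Since $|E(X)|\equiv|E(H)|\equiv r \pmod 2$, our witness for $X$ is an $(r+2)$-witness. Apply Lemma~\ref{lem:line} with $k=r+2$, starting with $W=\emptyset$. We show below that we always obtain an escape, that is, an $(r+3)$-witness for $X$ or for some $X+t_b$ with $b\in\Lambda$. A witness for $X$ suffices, by Lemma~\ref{lem:basic}(ii), and so does one with $b\in\{a,a'\}$. For any other $b$, move $b$ from $\Lambda$ to $W$ and apply Lemma~\ref{lem:line} again. This happens fewer than $2n$ times, and $a$ and $a'$ stay in $\Lambda$.

Suppose then that Lemma~\ref{lem:line} returns a graph $Z$. To obtain an escape we need an $(r+3-\lambda)$-witness for $X+Z$. If $\lambda\ge r+3$, any ordering will do. Otherwise, the support of $\pi Z$ has at most $\lambda+1<n$ vertices, so $\pi(X+Z)=H+\pi Z$ is non-empty. There are two cases.

First suppose that $\pi Z$ is empty. Then $\pi(X+Z)=H$, so we have an $r$-witness for $X+Z$. This suffices if $\lambda\ge3$. If $\lambda=2$, then $Z$ is a $4$-cycle on $\{a,a',u,v\}$ with $Z/a'a$ empty. Hence $Z=R$, and Step~2 provided an $(r+1)$-witness for $X+R$.

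Now suppose that $\pi Z$ is non-empty, and propose $(\pi Z,\pi(X+Z))$. From the refutation we get orderings of $Z/a'a$ and $(X+Z)/a'a$ with values $k_1$ and $k_2$, where $k_1+k_2\ge r+1$. Let $\delta=1$ if $aa'$ is an edge of $Z$, and so of $X+Z$, and let $\delta=0$ otherwise. The graph $Z/a'a$ has $\lambda+1$ vertices, and its number of edges is congruent to $\lambda+\delta$. Thus $k_1\le\lambda-2+\delta$ by Lemma~\ref{lem:basic}(i) and (iv). Undoing the identification gives an ordering of $X+Z$ of value at least $k_2+\delta\ge r+3-\lambda$, as required.

Altogether, the procedure makes $O(n^2)$ proposals and does a polynomial amount of work for each.
\end{proof}

\subsection{Bounding the number of proposals}

Used recursively, Lemma~\ref{lem:lift} could generate exponentially many proposals. We avoid this by remembering the points at which earlier proposals failed. A decomposition $(B_1,\dots,B_q)$ of $H$ is \emph{additive} at a point if $\sum_i\rk L_{B_i}=\rk L_H$ there. Note that the sum is never smaller than $\rk L_H$.

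\begin{lemma}\label{lem:chain}
Let $H$ be an Eulerian graph on $n$ vertices. Suppose that $\D_1,\dots,\D_h$ are decompositions of $H$ and $y^1,\dots,y^h$ are points such that each $\D_j$ is additive at $y^1,\dots,y^{j-1}$ but not at $y^j$. Then $h<n^4$.
\end{lemma}

\begin{proof}
Fix a point, write $L=L_H$ and $L_i=L_{B_i}$, and choose $N$ with $LNL=L$. We use the following classical criterion (see~\cite{marsaglia}): the ranks add if and only if
\begin{equation}\label{eq:add}
LNL_i=L_i\ \text{ for all $i$}\quad\text{and}\quad L_iNL_j=0\ \text{ for all }i\ne j .
\end{equation}
Indeed, if they add, the range of $L$ is the direct sum of the ranges of the $L_i$. So $L_j=LNL_j=\sum_iL_iNL_j$, and directness gives~\eqref{eq:add}. Conversely, \eqref{eq:add} gives $L_iNL_i=L_i$. The matrices $L_iN$ are then idempotents of rank $\rk L_i$, with pairwise products zero and sum $LN$, so their ranks add up to $\rk L$.

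Let $m=\binom n2$ and let $\beta_i\in\F^m$ be the incidence vector of $E(B_i)$. As $L_i$ is linear in $\beta_i$, condition~\eqref{eq:add} says that all the vectors $(\beta_i,\beta_i\otimes\beta_j)$ with $i\neq j$ lie in a subspace of $\F^{m+m^2}$ that depends only on $H$ and the point. The intersection of the subspaces for $y^1,\dots,y^j$ decreases strictly with $j$. Hence $h\le m+m^2<n^4$.
\end{proof}

\begin{proposition}\label{prop:dialogue}
Let $H$ be a non-complete Eulerian graph on $n$ vertices, none isolated, given with an ordering of value $r\le n-4$. There is a polynomial-time procedure that makes at most $n^4$ proposals for $H$ and, if each is answered by an $r$-refutation, ends with an $(r+1)$-witness for $H$.
\end{proposition}

\begin{proof}
If $H$ is disconnected, propose one component and the rest. If $H$ has a vertex of degree two, propose $(t,H+t)$, where $t$ is the triangle on this vertex and its neighbours. In both cases, Lemma~\ref{lem:twosum} turns the refutation into an $(r+1)$-witness. So assume that $H$ is connected with minimum degree at least four.

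Call two vertices \emph{twins} if they have the same closed neighbourhood. As $H$ is connected and not complete, some edge joins two different twin classes $P$ and $P'$, with $|P|\le|P'|$ say. A vertex $u\in P$ is adjacent to all of $P'$, so fewer than half of its neighbours are its twins. By Lemma~\ref{lem:majority}, we find a neighbour $v$ that is not a twin of $u$, together with an $(r-1)$-witness for $H'=H/uv$. We may assume that its value is exactly $r-1$, since otherwise undoing the contraction finishes the proof. The choice of $v$ and the degree bound ensure that $H'$ has no isolated vertex.

Suppose that $H'$ is complete, on $2j+1$ vertices, so that $r=j+1$. The other $2j$ vertices of $H$ form a clique, and each is adjacent to exactly one of $u$ and $v$. Let $A$ be the set of those adjacent to $u$. By symmetry and the degree bound, we may assume that $3\le|A|\le j$. Put $u$ first and $v$ last, and put the clique in positions $1,\dots,2j$ between them, with $A$ in odd positions. Then the vertices of $A$ and the $j$ vertices in even positions are all odd. This ordering has value at least $j+3>r$.

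If $H'$ is not complete, run the procedure recursively for $H'$ and $r-1$. Pass each of its proposals to Lemma~\ref{lem:lift}, which either finishes with an $(r+1)$-witness for $H$ or supplies the refutation needed to continue. If the recursive procedure ends with an $r$-witness for $H'$, undo the contraction.

It remains to filter the proposals for $H$ that arise in this way. Keep a list $\Y$, initially empty, of points at which $\rk L_H=r$. If a proposal is not additive at some point of $\Y$, that point gives an $r$-refutation, and we answer the proposal ourselves. Otherwise we make the proposal, $(B,B')$ say. When it is refuted, find a point with $\rk L_H\ge r$ and $\rk L_B+\rk L_{B'}>r$. If $\rk L_H>r$ there, we are done. If not, add the point to $\Y$ and continue.

By Lemma~\ref{lem:chain}, at most $n^4$ proposals pass the filter. Each of the at most $n$ levels of the recursion therefore invokes Lemma~\ref{lem:lift} at most $n^4$ times, and the total time is polynomial.
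\end{proof}

\subsection{Orientation algorithm}

We can now give the algorithm. Its input is a non-empty Eulerian graph $H$.

\begin{algo}\label{alg}
Choose any point $y$, and set $\Y=\{y\}$ and $r=\rk L_H(y)$.
\begin{enumerate}[label=\arabic*.]
\item Set $\D=(H)$.
\item For each $B\in\D$, find an ordering whose value $r_B$ is at least $\rk L_B(y)$ for all $y\in\Y$. If $\sum_Br_B>r$, go to Line~5.
\item If $r_B=c(B)$ for all $B\in\D$, return $\D$ and an $r$-witness for $H$.
\item Choose $B$ with $r_B<c(B)$, and run the procedure of Proposition~\ref{prop:dialogue} for $B$, on its support, and $r_B$. Refute each proposal that is not additive at some point of $\Y$, using that point. If a proposal is additive at every point of $\Y$, replace $B$ in $\D$ by its two graphs and go to Line~2. If the procedure ends, increase $r_B$ accordingly and go to Line~5.
\item Find a point $y$ with $\rk L_H(y)\ge r$ and $\sum_{B}\rk L_B(y)>r$. If $\rk L_H(y)=r$, add $y$ to $\Y$. Otherwise, set $\Y=\{y\}$ and $r=\rk L_H(y)$. Go to Line~1.
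\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:alg}
Algorithm~\ref{alg} runs in polynomial time and returns an ordering and a decomposition of $H$ such that the value of the ordering equals the cost of the decomposition.
\end{theorem}

\begin{proof}
In Lines~2--4, $L_H$ has rank $r$ and $\D$ is additive at every point of $\Y$. Hence, when Line~3 is reached, $\sum_Br_B=r$ and $r_B=\rk L_B(y)$ for all $B\in\D$ and $y\in\Y$. If the algorithm stops there, $\D$ has cost $r$. The witness has value at least $r$, and no ordering has value more than the cost of $\D$.

In Line~4, the inequality $r_B<c(B)$ implies that $B$ is not complete on its support. By parity, it also implies that $r_B\le s-4$, where $s$ is the size of the support. So Proposition~\ref{prop:dialogue} applies. A point of $\Y$ at which a proposal is not additive gives an $r_B$-refutation. Accepting a proposal keeps $\D$ additive on $\Y$.

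For the running time, let $n=|V(H)|$. Each graph in $\D$ has positive rank, so Line~2 is executed at most $r\le n$ times between consecutive visits to Line~1. By Lemma~\ref{lem:chain}, Line~5 adds fewer than $n^4$ points to $\Y$ before $r$ increases, and $r$ increases at most $n$ times.
\end{proof}

No ordering has value greater than the cost of any decomposition, so Theorem~\ref{thm:alg} gives the min--max formula.

\begin{theorem}\label{thm:minmax}
Let $H$ be an Eulerian graph. The maximum number of vertices of odd in-degree in an acyclic orientation of $H$ equals the minimum cost of a decomposition of $H$.
\end{theorem}

We now return to the original problem. Given $G=(V,E)$ and $T\subseteq V$, add a vertex $s_1$ joined to all of $V-T$, as in~\cite{thesis,kiraly}. Then add a vertex $s_2$ joined to every vertex that now has odd degree. Call the resulting Eulerian graph $H(G,T)$.

\begin{corollary}\label{cor:main}
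The maximum number of vertices whose in-degree has the parity prescribed by $T$, over all acyclic orientations of $G$, equals the minimum cost of a decomposition of $H(G,T)$. An optimal orientation and an optimal decomposition can be found in deterministic polynomial time. In particular, {\sc Acyclic Parity Orientation} can be solved in polynomial time, and the answer is NO if and only if $H(G,T)$ has a decomposition of cost less than $|V|$.
\end{corollary}

\begin{proof}
Consider an ordering of $H(G,T)$ that starts with $s_1$ and ends with $s_2$. These two vertices are even, and a vertex of $V$ is odd precisely if its in-degree in $G$ has the prescribed parity. By Lemma~\ref{lem:convert}, any optimal ordering can be converted into one of this form. Now apply Theorems~\ref{thm:alg} and~\ref{thm:minmax}.
\end{proof}

To illustrate the corollary, let $G$ be the $p\times q$ grid with $p$ and $q$ even (compare~\cite{gps26}). Colour its inner faces like a chessboard with black corners. The edges on no black face form a matching $M$ along the boundary. If $V-T$ consists of the ends of some edges of $M$, then $H(G,T)$ is the sum of the black $4$-cycles and one triangle through $s_1$ or $s_2$ for each edge of $M$. The total cost is $pq-2$, so there is no acyclic $T$-odd orientation.

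A graph is \emph{dual-critical} if it has an acyclic orientation in which all vertices but one have odd in-degree. Kir\'aly and Kisfaludi-Bak~\cite[Section~2]{kiraly} state that $G$ has an acyclic $T$-odd orientation for every $T\subsetneq V$ with $|T|\equiv|E|\pmod2$ if and only if $G$ is dual-critical or $G-v$ is dual-critical for every vertex $v$. Characterizing these graphs is a second Egres problem (see~\cite{gps26}). Applying Corollary~\ref{cor:main} with all but one vertex in $T$ answers it as well.

\begin{corollary}
Each of the following can be decided in deterministic polynomial time: whether a graph is dual-critical, and whether it has an acyclic $T$-odd orientation for every $T\subsetneq V$ with $|T|\equiv|E|\pmod 2$.
\end{corollary}

\section{Discussion}

We have shown that parity and complete graphs together account for every obstruction to an acyclic orientation with prescribed in-degree parities. Complete graphs cannot be left out. For example, $\rho(K_7)=3$, but it is easily checked that every other decomposition of $K_7$ costs more than three.

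Our algorithm has a large running time, which we have not tried to optimize. Although its output is combinatorial, it works in a finite field to prove Lemma~\ref{lem:majority} and Lemma~\ref{lem:line}. It would be interesting to have direct proofs of these lemmas, which might lead to a faster algorithm based on augmenting paths.

Another question concerns matroids. A $2$-connected graph is dual-critical precisely if its cographic matroid has an odd ear-decomposition~\cite{kiraly}. For matroids represented over a field of characteristic two, the minimum number of even ears can be computed in randomized polynomial time~\cite{szegedy,thesis}; see also~\cite{bai}. Our proof relies on splitting vertices and on adding triangles, and it does not apply in that generality. Whether there is a deterministic algorithm for all binary matroids, and what takes the place of complete graphs there, remains open.

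\end{document}
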